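\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\wt}{\mathrm{wt}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
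\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\title{Algebraic cobordism of smooth morphisms in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth variety over a field of characteristic $p>0$. We determine, up to a positive multiple and in large relative dimension, which classes in the algebraic cobordism with bundles of $X$ are represented by smooth projective morphisms. The only condition is the one imposed by the rank of the relative tangent bundle. Equivalently, all the generalized Miller--Morita--Mumford classes of a smooth family over $X$ can be prescribed at once, up to a common factor. It follows that every smooth projective variety of large dimension has a multiple that is cobordant to a variety fibring smoothly over $\Proj^n$. These statements are false over $\C$. There we show that, over a simply connected base and after a stabilization, Hodge theory gives the only obstruction.
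\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A cobordism class on a variety $X$ is represented by a family of varieties parametrized by $X$. When Yokura's universal bivariant theory \cite{Yo} is built from smooth morphisms, all members of the family are nonsingular. The algebraic cobordism of Levine and Morel \cite{LM} allows singular members. The bivariant theories of Annala and Yokura \cite{AY}, which exist over a general base ring and whose cycles may carry vector bundles, allow derived ones as well. This paper measures what is lost by insisting on nonsingular members. In other words, we ask \emph{when the singular fibres of a morphism can be removed by a cobordism}. This is an algebraic form of the fibring problem of Conner and Floyd \cite{CF}.

There are two classical obstructions. The first is formal. If $\pi\colon V\to X$ is smooth of relative dimension $d$, then its relative tangent bundle $T_\pi$ has rank $d$, so every characteristic class of $\pi$ that involves some $c_j(T_\pi)$ with $j>d$ vanishes. The second is transcendental. If $X$ is a simply connected complex projective manifold, then the Hodge bundles of $\pi$ are trivial, and Riemann--Roch turns this into further relations. For instance, a complex variety that fibres smoothly over $\Proj^1$ has signature zero, as does any closed oriented manifold that fibres over the $2$-sphere \cite{CHS}.

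We show that in positive characteristic the formal obstruction is the only one, on every base, once $d$ is large and classes are taken up to a multiple.

\subsection*{Summary of main results}

In the following statement $c_j$ and $e_j$ are variables of degree $j$.

\begin{thm}\label{MainThm}
Let $X$ be a smooth quasi-projective variety of dimension at most $n$, where $n\geq 1$, over a field of characteristic $p>0$. Let $d\geq 64n$ and $r\geq 0$, and let
$$\kappa\colon \Q[c_1,\dots,c_d,e_1,\dots,e_r]\to \CH^*(X)\otimes\Q$$
be any linear map lowering degrees by $d$. Then there exist a smooth projective morphism $\pi\colon V\to X$ of relative dimension $d$, a vector bundle $\cE$ of rank $r$ on $V$, and an integer $M>0$, such that
$$\pi_*P\bigl(c_1(T_\pi),\dots,c_d(T_\pi),c_1(\cE),\dots,c_r(\cE)\bigr)=M\kappa(P)\quad\text{for all }P.$$
\end{thm}

Let $f\colon Y\to X$ be a projective morphism of smooth varieties, and put $T_f=T_Y-f^*T_X$. We say that $f$ is \emph{fibred} if a positive multiple of its class in rational algebraic cobordism is the class of a smooth projective morphism to $X$. Fix a smooth projective surface $\Sigma$ with Chern numbers $c_2=0$ and $c_1^2\neq0$. An example is the blow up at four points of the product of $\Proj^1$ with a curve of genus two. Multiplication by $[\Sigma]$ is injective on rational cobordism.

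\begin{cor}\label{MorphismCor}
Let $X$ be as in Theorem \ref{MainThm}, and let $f\colon Y\to X$ have relative dimension $d$.
\begin{enumerate}
\item If $d\geq 64n$, then $f$ is fibred if and only if $f_*P(T_f)=0$ in $\CH^*(X)\otimes\Q$ for every $P$ in the ideal $(c_{d+1},c_{d+2},\dots)$.
\item For every $f$, the morphism $Y\times\Sigma^s\to X$ is fibred for all large $s$.
\end{enumerate}
\end{cor}

So the smooth morphisms span all of rational algebraic cobordism once $[\Sigma]$ is inverted. Pushing forward to the point gives the following answer to the fibring problem.

\begin{cor}\label{FibringCor}
Let $X$ be a connected smooth projective variety of dimension $n\geq1$ with nonzero Euler number, over a field of characteristic $p>0$. For every smooth projective variety $Y$ of dimension at least $65n$, there is a smooth projective morphism $V\to X$ such that the Chern numbers of $V$ are those of $Y$ multiplied by a positive integer.
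\end{cor}

This applies to $X=\Proj^1$ and $Y=\Proj^{66}$, so even the signature obstruction disappears. Part of the argument works over any field, and it shows exactly what replaces Corollary \ref{MorphismCor}(2) over a simply connected complex base. Let $T_y$ denote the Hirzebruch class, recalled in Section \ref{HodgeSect}.

\begin{thm}\label{StableThm}
Let $X$ be a connected smooth quasi-projective variety of dimension $n\geq1$ over any field, and let $f\colon Y\to X$ be projective with $Y$ smooth.
\begin{enumerate}
\item If $f_*T_y(Y)\in\Q[y]\cdot T_y(X)$, then $Y\times\Sigma^{2n}\to X$ is fibred.
\item Suppose that $X$ is projective over $\C$ and simply connected. If $Y\times\Sigma^s\to X$ is fibred for some $s$, then $f_*T_y(Y)\in\Q[y]\cdot T_y(X)$.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{MainThm} has three ingredients. An interpolation argument reduces the problem from $X$ to a projective space. Projection from a point then turns a smooth family over $\Proj^{N+1}$ into smooth families over $\Proj^N$ with characteristic classes in higher codimension. Finally, the families that start the induction are resolved quotients of supersingular abelian schemes over $\Proj^N$. The characteristic is used only in this last step.

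\subsection*{Related work}

Cobordism with bundles was introduced by Lee and Pandharipande \cite{LeeP} and made bivariant in \cite{AY}. Chern classes and Riemann--Roch for the theories of \cite{AY} are due to Annala \cite{An}. The coefficient ring in positive and mixed characteristic is the subject of recent work of Bachmann--Hopkins \cite{BH}, Buchanan \cite{Bu} and Chen--Ding \cite{CD}. We use neither those results nor resolution of singularities.

Koll\'ar and Voisin \cite{KV} proved that, in characteristic zero, integral Chow groups are generated by pushforwards of Chern classes along \emph{flat} morphisms. Huang \cite{Hu} extended this to cobordism. In their setting one may cut the total space by divisors, which creates singular fibres. In ours the cycle itself has to be smooth over the base.

In topology, the formal obstruction is encoded in the Madsen--Tillmann spectrum \cite{GMTW}. Ebert \cite{Eb} proved that generalized Miller--Morita--Mumford classes of holomorphic families are independent when the base is allowed to vary. In Theorem \ref{MainThm} the base is fixed in advance. It is known that projective bundles account for the kernel of the $\chi_y$-genus (see \cite{To,Ko}), and the elements $z_m$ of Section \ref{GeneratorSect} are a version of this fact. The class $f_*T_y(Y)$ is the motivic Hirzebruch class of Brasselet, Sch\"urmann and Yokura \cite{BSY}.

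The abelian schemes of Section \ref{FamilySect} are the higher dimensional form of Moret-Bailly's pencil of abelian surfaces \cite{MB}. The idea of dividing that pencil by an automorphism of order two or three, and resolving, appears in Schr\"oer's construction of nonliftable Calabi--Yau threefolds \cite{Sch}.

\subsection*{Structure of the paper}

In \S\ref{BackgroundSect} we describe rational cobordism with bundles by characteristic classes and recall the Hodge classes of a family. In \S\ref{BundleSect} we carry out the constructions that work over any field and prove Theorem \ref{StableThm}. The supersingular families are built in \S\ref{FamilySect}. Theorem \ref{MainThm} and its corollaries are proved in \S\ref{ProofSect}.

\subsection*{Future work}

Our results fall short of a full description of the cobordism of smooth morphisms. They are rational, and we do not control the integer $M$. They describe the classes of smooth families and say nothing about relations among the families. The fibres of $V\to X$ may be disconnected. In characteristic zero we give no criterion without the factor $\Sigma^s$. Finally, the constant $64$ is not meant to be sharp. Some bound on $d$ is needed, because smooth families of curves over $\Proj^1$ have $\pi_*c_1(T_\pi)^2=0$ in every characteristic \cite{Sz}.

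\section{Rational cobordism with bundles}\label{BackgroundSect}

Varieties are quasi-projective over a field $k$ and need not be connected. We write $A^*(X)=\CH^*(X)\otimes\Q$. The projective bundle $\Proj(E)$ parametrizes rank one quotients of $E$, and $t\in A^1(\Proj^N)$ is the hyperplane class. An integer $r\geq0$ is fixed. By the splitting principle, it will be enough to work with lists of $r$ line bundles.

\subsection{Characteristic classes}

Let
$$B=\Q[b_1,b_2,\dots]\subset R=B[u_1,\dots,u_r],\qquad b_0=1.$$
We give each variable a \emph{degree} and a \emph{weight}:
$$\deg b_m=m,\quad \wt\, b_m=m-1,\qquad \deg u_a=\wt\, u_a=1.$$
The word homogeneous refers to the degree, and $R_\delta$ is the part of degree $\delta$. Let $W_i\subset R$ be the ideal spanned by the monomials of weight at least $i$. We will use two elementary facts. The degree of a monomial minus its weight is the number of its factors $b_m$. Every variable except $b_1$ has weight at least half of its degree.

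Put $Q(x)=\sum_{m\geq0}b_mx^m$ and $F(x)=Q(x)/x$. Let $Q(E)$ be the multiplicative characteristic class that equals $\prod Q(x_a)$ on a bundle with Chern roots $x_a$.

\begin{defn}\label{OmegaDef}
For a smooth variety $X$, set
$$\Omega^{-d}(X)=\bigoplus_i A^i(X)\otimes R_{d+i},\qquad \Omega^*(X)=A^*(X)\otimes R.$$
Let $f\colon Y\to X$ be a projective morphism of smooth varieties, of relative dimension $d$. We put $f_!(\alpha)=f_*(Q(T_f)\alpha)$. For line bundles $L_1,\dots,L_r$ on $Y$ we put
$$[Y\to X;L_1,\dots,L_r]=f_!\exp\Bigl(\sum_a u_ac_1(L_a)\Bigr)\in\Omega^{-d}(X).$$
Line bundles that are not mentioned are trivial.
\end{defn}

\begin{rem}
For $r=0$ this is the usual description of rational algebraic cobordism: see \cite{LM} in characteristic zero, and \cite{NSO} for $\mathrm{MGL}^{2*,*}(X)\otimes\Q$ in general. For $r=1$ the product corresponds to the product $\bullet_\otimes$ of \cite{AY}. The proofs below use only Definition \ref{OmegaDef}.
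\end{rem}

\subsection{Fibred classes}

\begin{defn}
A class $\alpha\in\Omega^{-d}(X)$ is \emph{fibred} if $M\alpha=[V\to X;L_1,\dots,L_r]$ for an integer $M>0$ and a smooth projective morphism $V\to X$ of relative dimension $d$, where $V$ may be empty. It is \emph{reversible} if both $\alpha$ and $-\alpha$ are fibred. We write $\cS(X)$ and $\cS^\pm(X)$ for the $\Q$-linear spans of the fibred classes and of the reversible classes.
\end{defn}

Taking disjoint unions, we see that the fibred classes of a given degree form a convex cone. Hence every element of $\cS^\pm(X)\cap\Omega^{-d}(X)$ is reversible, and in particular fibred.

\begin{lem}\label{BasicLem}
\noindent
\begin{enumerate}
\item $\cS(X)$ is an $R$-subalgebra of $\Omega^*(X)$, and $\cS^\pm(X)$ is an ideal of $\cS(X)$.
\item Both $\cS$ and $\cS^\pm$ are preserved by pullbacks, and by $f_!$ when $f$ is smooth and projective.
\item $\cS(X)\subset\bigoplus_iA^i(X)\otimes W_i$.
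\end{enumerate}
\end{lem}

\begin{proof}
Smooth projective morphisms are stable under base change and composition, which gives (2). The product of two classes of smooth morphisms is the class of their fibre product, equipped with the tensor products of the line bundles. The class $[\Proj^m]$ is $(m+1)b_m$ plus a polynomial in the earlier variables, and $u_a$ is the class of an elliptic curve on which $L_a$ has degree one. So $\cS(pt)=R$, and (1) follows.

If $\pi$ is smooth of relative dimension $d$, then every monomial in $Q(T_\pi)=\prod_{a=1}^dQ(x_a)$ has at most $d$ factors $b_m$. In degree $d+i$ this says that its weight is at least $i$, which proves (3).
\end{proof}

\subsection{Hodge classes}\label{HodgeSect}

For a smooth projective morphism $\pi\colon V\to X$, define
$$H(V)=\sum_{a,c}(-1)^c\,\ch\bigl(R^c\pi_*\Omega^a_{V/X}\bigr)\,y^a=\sum_iH_i(y),\qquad H_i(y)\in A^i(X)[y].$$
When $X=\Proj^N$ we regard $H_i(y)$ as a polynomial with rational coefficients. By Grothendieck--Riemann--Roch \cite[\S15.2]{Fu},
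\begin{equation}\label{GRREq}
H(V)=\pi_*\prod_{a=1}^d\Bigl(x_a+(1+y)\frac{x_a}{e^{x_a}-1}\Bigr),
\end{equation}
where the $x_a$ are the Chern roots of $T_\pi$. Write $x/(e^x-1)=\sum\beta_ix^i$. Recall that $\beta_i\neq0$ for even $i$.

The \emph{Hirzebruch class} $T_y$ is the multiplicative class of the series
$$x+\frac{(1+y)x}{e^{(1+y)x}-1}.$$
Let $\chi_y\colon B\to\Q[y]$ be the ring homomorphism that sends $Q(x)$ to this series. Then
\begin{equation}\label{ChiEq}
\chi_y(b_1)=\frac{1-y}{2},\qquad \chi_y(b_2)=\frac{(1+y)^2}{12}.
\end{equation}

\begin{lem}\label{HodgeLem}
Let $V\to X$ be smooth and projective of relative dimension $d\geq1$. Let $\alpha_i\in A^i(X)\otimes B_{d+i}$ be the components of $[V\to X]$.
\begin{enumerate}
\item $\chi_y(\alpha_i)=(1+y)^iH_i(y)$.
\item For $i\geq1$, the derivative $H_i'(-1)$ is $\beta_{i+1}$ times the coefficient of $b_1^{d-1}b_{i+1}$ in $\alpha_i$.
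\end{enumerate}
\end{lem}

\begin{proof}
The series defining $T_y$ is obtained from the one in \eqref{GRREq} by substituting $(1+y)x$ for $x$ and dividing by $1+y$. This gives (1). Now differentiate the product in \eqref{GRREq} at $y=-1$. The part of degree $d+i$ is $\beta_{i+1}\sum_ax_a^{i+1}\prod_{c\neq a}x_c$, and this sum is the coefficient of $b_1^{d-1}b_{i+1}$ in $\prod_aQ(x_a)$.
\end{proof}

\section{Constructions with projective bundles}\label{BundleSect}

In this section the field $k$ is arbitrary. Let $E$ be a vector bundle with Chern roots $x_a$, let $\pi\colon\Proj(E)\to X$ be the projection, and put $h=c_1(\OO(1))$. We have $T_\pi=E^\vee(1)-\OO$ in $K$-theory, so the pushforward formula for projective bundles gives
\begin{equation}\label{PushEq}
\pi_!(h^j)=\sum_ax_a^j\prod_{c\neq a}F(x_a-x_c).
\end{equation}
The right hand side is the sum of the residues of $h^j\prod_aF(h-x_a)\,dh$. This description remains valid when some of the roots coincide.

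\subsection{Families over projective spaces}

\begin{defn}
For $j,N\geq0$, let $J_j(N)$ be the homogeneous ideal of those $\phi\in R$ for which $\phi\,t^j\in\cS(\Proj^N)$. Define $J_j^\pm(N)$ in the same way using $\cS^\pm$.
\end{defn}

We have $J_0(N)=R$. By Lemma \ref{BasicLem}(3), we have $J_j(N)\subset W_j$ for $j\leq N$.

\begin{lem}\label{SplitLem}
If $\sum_j\phi_jt^j\in\cS(\Proj^N)$, then $\phi_j\in J_j(N)$ for all $j$. The same holds for $\cS^\pm$ and $J_j^\pm$.
\end{lem}

\begin{proof}
The endomorphism of $\Proj^N$ that raises the coordinates to the power $m$ pulls $t^j$ back to $m^jt^j$. Take $m=1,\dots,N+1$ and invert the Vandermonde matrix.
\end{proof}

The next lemma drives the induction in Section \ref{ProofSect}.

\begin{lem}\label{ShiftLem}
\noindent
\begin{enumerate}
\item For $j\geq1$ and $m\geq0$ we have $b_mJ_j(N+1)\subset J_{j+m-1}(N)$. In particular $J_j(N+1)\subset J_{j-1}(N)$. The same holds for $J^\pm$.
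\item For $j\geq 0$ we have $u_aJ_j(N)\subset J_{j+1}(N)$.
\end{enumerate}
\end{lem}

\begin{proof}
The blow up of $\Proj^{N+1}$ at a rational point is the projective bundle $\pi\colon\Proj(\OO\oplus\OO(1))\to\Proj^N$, and the hyperplane class pulls back to $h$. Let $\phi\in J_j(N+1)$. By Lemma \ref{BasicLem} and \eqref{PushEq}, the ring $\cS(\Proj^N)$ contains
$$\pi_!(\phi h^j)=\phi\,t^jF(t)=\sum_{m\geq0}b_m\phi\,t^{j+m-1}.$$
Now apply Lemma \ref{SplitLem}. The argument for $J^\pm$ is identical.

The identity of $\Proj^N$ with $L_a=\OO(1)$ has class $\exp(u_at)$. Hence $u_at\in\cS(\Proj^N)$, which proves (2).
\end{proof}

\subsection{Generators of the coefficient ring}\label{GeneratorSect}

For $m\geq3$ define
$$z_m=\begin{cases}b_m&\text{if $m$ is odd,}\\ (m+1)b_m+\displaystyle\sum_{\substack{a+c=m\\ a,c\geq2}}b_ab_c&\text{if $m$ is even.}\end{cases}$$
Then $B=\Q[b_1,b_2,z_3,z_4,\dots]$. Let $\fz$ be the ideal of $B$ generated by the $z_m$.

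\begin{lem}\label{ZLem}
For all $N$ and all $m\geq3$ the following hold.
\begin{enumerate}
\item $z_m\in J_j(N)$ for $j\leq m-2$. If $m$ is odd, this also holds for $j=m-1$.
\item $z_m\in J_j^\pm(N)$ for $j\leq m-3$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L$ be a line bundle on a smooth variety, and put $x=c_1(L)$. By \eqref{PushEq}, the classes of $\Proj(\OO\oplus L)$ and $\Proj(\OO^{\oplus2}\oplus L)$ over the base are the power series
$$\Phi(x)=F(x)+F(-x),\qquad \Psi(x)=F(x)^2+F'(-x)+2b_1F(-x).$$
For even $j\geq2$, the coefficient of $x^j$ is $2b_{j+1}$ in $\Phi$, and it is $z_{j+2}+4b_1b_{j+1}$ in $\Psi$. Taking $L=\OO(1)$, we find that $z_{j+1}$ and $z_{j+2}$ lie in $J_j(N)$ for every $N$. Lemma \ref{ShiftLem}(1) allows us to lower $j$, which proves (1).

Let $C$ be an elliptic curve with origin $o$. On $\Proj^N\times C$ take $L=\OO(1)\boxtimes\OO(\pm o)$, and regard the two projective bundles as smooth families over $\Proj^N$. Since $T_C$ is trivial, their classes are $\pm\Phi'(t)$ and $\pm\Psi'(t)$. These classes are therefore reversible. So $z_{j+1}$ and $z_{j+2}$ lie in $J^\pm_{j-1}(N)$ for every $N$, and (2) follows in the same way.
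\end{proof}

\begin{cor}\label{ZCor}
\noindent
\begin{enumerate}
\item A homogeneous element of $B$ lies in $\fz$ if and only if it is killed by $\chi_y$.
\item If $\phi\in R$ is homogeneous of positive degree, then $\phi\cdot\cS(X)\subset\cS^\pm(X)$.
\end{enumerate}
\end{cor}

\begin{proof}
A projective bundle has $H_i=0$ for $i>0$. By Lemma \ref{HodgeLem}(1), $\chi_y$ kills the nonconstant coefficients of $\Phi$ and $\Psi$, and hence it kills $\fz$. By \eqref{ChiEq}, $\chi_y$ is injective on each homogeneous part of $\Q[b_1,b_2]$. This proves (1).

For (2) it suffices to show that the ideal $\cS^\pm(pt)$ of $R$ contains $b_1$, $b_2$, the $z_m$ and the $u_a$. A curve of genus $g$ has class $(2-2g)b_1$, which takes both signs. Modulo $b_1$, the plane has class $3b_2$ and its blow up at two points has class $-3b_2$. The $z_m$ are covered by Lemma \ref{ZLem}(2) with $j=0$. For $u_a$, use line bundles of degrees $1$ and $-1$ on an elliptic curve.
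\end{proof}

\subsection{From projective space to an arbitrary base}

\begin{prop}\label{TransferProp}
Let $X$ be a smooth variety of dimension at most $n$, let $N=2n-1$, and let $1\leq i\leq n$. There is an element $\theta_i\in B$, homogeneous of degree $n-1$ and congruent to $b_1^{n-1}$ modulo $W_1$, such that
$$J_{n-1+i}(N)\cdot A^i(X)\subset\cS(X)\qquad\text{and}\qquad\theta_i\,J_i(N)\cdot A^i(X)\subset\cS(X).$$
The same inclusions hold with $J^\pm$ and $\cS^\pm$.
\end{prop}

\begin{proof}
For a vector bundle $E$, let $\nu_j(E)=j!\,\ch_j(E)$ be the power sums of its Chern roots. Put
$$\nu(E)=(\nu_1(E),\dots,\nu_n(E))\in\bigoplus_{j=1}^nA^j(X).$$
If $E$ has rank $n$, then \eqref{PushEq} gives $\pi_!(h^j)=\Theta_j(\nu(E))$ for a universal polynomial $\Theta_j\in B[\nu_1,\dots,\nu_n]$. Here we discard the terms of codimension greater than $n$. Fix $\phi\in J_j(N)$.

We first claim that $\phi\,\Theta_j(\nu(E))\in\cS(X)$ for every globally generated bundle $E$, of any rank. Suppose that $k$ is infinite. If the rank of $E$ exceeds $n$, then a general section vanishes nowhere, and dividing by it does not change $\nu(E)$. Adding a trivial summand does not change $\nu(E)$ either. So we may assume that the rank is $n$. Then $\Proj(E)$ has dimension at most $N$, and $N+1$ general sections generate $\OO(1)$. They define a morphism $\Proj(E)\to\Proj^N$ that pulls $t$ back to $h$. Therefore $\phi h^j\in\cS(\Proj(E))$, and the claim follows by applying $\pi_!$. If $k$ is finite, then the general choices can be made over a finite extension $k'$, and we push forward along the finite \'etale morphism $X_{k'}\to X$.

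The vectors $\nu(E)$ with $E$ globally generated span $\bigoplus_{j\geq1}A^j(X)$. Indeed, the Chern character identifies $K^0(X)\otimes\Q$ with $A^*(X)$. Moreover, for any bundle $E$, the twist $E(m)$ is globally generated for large $m$, and $\nu(E(m))$ is a polynomial in $m$.

Now let $E_1,\dots,E_s$ be globally generated. The polynomial map
$$(m_1,\dots,m_s)\mapsto\phi\,\Theta_j\Bigl(\sum_am_a\nu(E_a)\Bigr)\in\Omega^*(X)/\cS(X)$$
vanishes at all tuples of nonnegative integers, so it vanishes identically. It follows that $\phi\,\Theta_j(v)\in\cS(X)$ for \emph{every} $v\in\bigoplus_{j\geq1}A^j(X)$. Take $v=m\xi$ with $\xi\in A^i(X)$, and extract the term that is linear in $m$. We obtain
$$\theta_{j,i}\,\phi\,\xi\in\cS(X),$$
where $\theta_{j,i}\in B$ is the coefficient of the monomial $\nu_i$ in $\Theta_j$. It is homogeneous of degree $n-1+i-j$.

For $j=n-1+i$, the part of \eqref{PushEq} of codimension $i$ is the complete symmetric polynomial of degree $i$. Hence $\theta_{n-1+i,i}=1/i$, which gives the first inclusion. For $j=i$, the coefficient of $b_1^{n-1}$ in \eqref{PushEq} is $\sum_ax_a^i=\nu_i$. Hence $\theta_i:=\theta_{i,i}$ is congruent to $b_1^{n-1}$ modulo $W_1$, which gives the second. The proof for $\cS^\pm$ is the same.
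\end{proof}

\begin{proof}[Proof of Theorem \ref{StableThm}]
Take $r=0$, and let $\alpha_i\in A^i(X)\otimes B$ be the components of $\alpha=[Y\to X]$. We have $\chi_y(\alpha)=f_*T_y(Y)/T_y(X)$. By Corollary \ref{ZCor}(1), the condition $f_*T_y(Y)\in\Q[y]\cdot T_y(X)$ therefore says that $\alpha_i\in A^i(X)\otimes\fz$ for all $i\geq1$. Note also that $[\Sigma]$ is a nonzero multiple of $b_2$.

Assume that the condition holds. By Lemma \ref{ZLem} we have $\fz\subset J_1(N)$ for every $N$. Lemma \ref{ShiftLem} then gives $b_2^{j-1}\fz\subset J_j(N)$ for all $j\geq1$ and all $N$. By the first inclusion of Proposition \ref{TransferProp}, we get $b_2^{2n-2}\alpha\in\cS(X)$. So $b_2^{2n}\alpha$ is reversible by Corollary \ref{ZCor}(2). This proves (1).

In the situation of (2), the theorem of the fixed part \cite[\S4.1]{De} shows that the Hodge bundles of every smooth projective family over $X$ are trivial. By Lemma \ref{HodgeLem}(1), $\chi_y$ maps $\cS(X)$ into $A^0(X)[y]$. Since $\chi_y(b_2)\neq0$, the condition follows.
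\end{proof}

\section{Supersingular families over projective spaces}\label{FamilySect}

From now on $k$ has characteristic $p>0$. Here we construct smooth families over $\Proj^N$ whose Hodge classes are far from constant. The precise statement is the following.

\begin{prop}\label{FamilyProp}
Let $N\geq1$.
\begin{enumerate}
\item There is a smooth projective morphism $V\to\Proj^N$ of relative dimension $N+1$ such that $H_i'(-1)\neq0$ for every odd $i\leq N$.
\item Let $y_0\in\C$ be different from $-1$. Then there is a smooth projective morphism $V\to\Proj^N$ of relative dimension at most $N+2$ with $H_1(y_0)\neq0$, or else there is a smooth projective morphism $V\to\Proj^{N+1}$ of relative dimension $2N+4$ with $H_2(y_0)\neq0$.
\end{enumerate}
\end{prop}

It is enough to construct the families over a finite field $k_1$, which we may enlarge freely. Indeed, composing with the finite \'etale morphism $\Proj^N_{k_1}\to\Proj^N_{\F_p}$ multiplies $H(V)$ by $[k_1:\F_p]$, and we can then extend scalars from $\F_p$ to $k$.

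\subsection{The abelian schemes}

\begin{cons}\label{AbelianCons}
Let $E_0$ be a supersingular elliptic curve over $k_1$. We consider three actions of a cyclic group $G$, of order $\ell$ prime to $p$, on an abelian variety $A_1$.
\begin{enumerate}
\item[(a)] $p$ is odd, $\ell=2$, $A_1=E_0$, and the generator acts by $-1$.
\item[(b)] $p$ is odd, $\ell=4$, $A_1=E_0^2$, and a generator acts by $(v,w)\mapsto(-w,v)$.
\item[(c)] $p=2$, $\ell=3$, $A_1=E_0$ is the curve $w^2+w=v^3$, and a generator multiplies $v$ by a primitive cube root of unity.
\end{enumerate}
In each case the action extends to an action of the cyclotomic ring $\Z[\zeta_\ell]$. We assume that $A_1[\ell]$ and the $\ell$-th roots of unity are rational over $k_1$, and we identify the latter with the complex roots of unity.

Let $P=\Proj^N$, choose $g\geq N+1$, and put $A=A_1^g$ and $\fa=\Lie(A)$. Choose a faithful character $\chi$ of $G$ such that $\chi^{-1}$ occurs in $\fa$. It occurs with multiplicity $g$, so there is an equivariant line subbundle
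$$S=\OO(-1)\otimes\chi^{-1}\subset\fa\otimes\OO_P.$$
Since $E_0$ is supersingular, the Frobenius kernel of $A$ is a power of $\alpha_p$. It is therefore canonically the Frobenius kernel of the vector group $\fa$. So the kernel $D$ of the Frobenius morphism $S\to S^{\otimes p}$ of vector groups is a $G$-stable finite flat subgroup of $A\times P$. We set
$$\cA=(A\times P)/D.$$
This is an abelian scheme over $P$ with an action of $G$. It is projective, because it is finite over $A^{(p)}\times P$.
\end{cons}

\begin{lem}\label{LieLem}
Let $\omega=\Lie(\cA/P)^\vee$. In the equivariant $K$-theory of $P$ we have
$$[\omega]=[\fa^\vee\otimes\OO]-[\OO(1)\otimes\chi]+[\OO(p)\otimes\chi^p].$$
Moreover, the fixed locus in $\cA$ of any $\gamma\neq1$ in $G$ is a disjoint union of sections.
\end{lem}

\begin{proof}
The Lie complex of $D$ can be computed from any presentation of $D$ as the kernel of an isogeny of smooth commutative groups. The two presentations at hand give the complexes $[S\xrightarrow{0}S^{\otimes p}]$ and $[\fa\otimes\OO\to\Lie(\cA/P)]$. So there is an equivariant exact sequence
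$$0\to S\to\fa\otimes\OO\to\Lie(\cA/P)\to S^{\otimes p}\to0,$$
which proves the formula.

The fixed locus of $\gamma$ is smooth over $P$, because $\ell$ is invertible. Since $1-\gamma$ divides $\ell$ in $\Z[\zeta_\ell]$, this locus is contained in $\cA[\ell]=A[\ell]\times P$.
\end{proof}

\subsection{The resolved quotients}

Put
$$\rho(v)=\frac{1+yv}{1-v}=1+(1+y)\frac{v}{1-v}.$$
Let $\gamma\neq1$ be an element of $G$, and let $f_\gamma>0$ be the number of its fixed sections. Let $x_a$ be the Chern roots of the eigenbundles of $\gamma$ on $\omega$, and let $\eta_a$ be the corresponding eigenvalues. We define
\begin{equation}\label{TraceDef}
\tau_\gamma=f_\gamma\prod_a\rho(\eta_ae^{x_a})\in\C[y][t]/(t^{N+1}).
\end{equation}
Write $\zeta=\chi(\gamma)$. By Lemma \ref{LieLem}, over the field $\C(y)$ we have
\begin{equation}\label{TraceEq}
\tau_\gamma=f_\gamma\cdot\frac{\rho(\zeta^pe^{pt})}{\rho(\zeta e^t)}\cdot\prod_\eta\rho(\eta),
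\end{equation}
where $\eta$ runs over the eigenvalues of $\gamma$ on $\fa^\vee$.

\begin{lem}\label{QuotientLem}
There is a smooth projective morphism $V\to P$ of relative dimension $\dim A$ such that, for every $i\geq1$, the polynomial $H_i(y)$ is the coefficient of $t^i$ in $\frac1\ell\sum_{\gamma\neq1}\tau_\gamma$.
\end{lem}

\begin{proof}
Let $\pi\colon U\to P$ be smooth and projective, with a fibrewise action of $G$. Put
$$\bH(U)=\sum_{a,c}(-1)^c[R^c\pi_*\Omega^a_{U/P}]\,y^a\in K^0_G(P)[y].$$
We call an element of $K^0_G(P)[y]$ \emph{constant} if it is pulled back from a point. We will use two operations.

\emph{Blowing up.} Let $\sigma\colon U'\to U$ be the blow up along a $G$-stable subscheme $Z$ that is smooth over $P$ and has codimension $m$. There are canonical isomorphisms $\sigma_*\Omega^a_{U'/P}\cong\Omega^a_{U/P}$ and $R^c\sigma_*\Omega^a_{U'/P}\cong\Omega^{a-c}_{Z/P}$ for $0<c<m$, and the higher direct images vanish \cite[Chapter IV]{Gr}. Hence
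$$\bH(U')=\bH(U)+\sum_{0<c<m}(-y)^c\,\bH(Z).$$
If $Z$ is a disjoint union of projective bundles over $P$, then $\bH(U')-\bH(U)$ is constant.

\emph{Dividing.} Let $G'\subset G$ be a subgroup that acts through a group of prime order, and suppose that its fixed locus is a divisor. Along this divisor the action is \'etale locally the multiplication of one fibre coordinate by roots of unity. So $U/G'$ is smooth and projective over $P$, and its relative differential forms are the invariant forms on $U$. Hence $\bH(U/G')=\bH(U)^{G'}$.

If a group of prime order acts by a scalar on the normal bundle of each component of its fixed locus, then blowing up the fixed locus makes it a divisor. This settles the case $\ell=2$: we blow up the fixed sections of $\cA$ and divide.

For $\ell=3$, we first blow up the fixed sections. Let $T_1$ and $T_2$ be the eigenbundles of $\Lie(\cA/P)$ with characters $\chi$ and $\chi^2$. The new fixed components are copies of the bundles of lines in $T_1$ and in $T_2$. The normal bundle of the component coming from $T_a$ is $\OO(-1)\oplus T_{3-a}(1)$. The characters of its two summands are $\chi^a$ and $\chi^{3-2a}=\chi^a$. So we may blow up once more and divide.

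For $\ell=4$, we blow up $\cA[2]$ and divide by $-1$. The fixed locus of the remaining involution is the image of the fixed locus of a generator of $G$. It lies in the exceptional divisor and consists of bundles of lines in eigenbundles of $\Lie(\cA/P)$. We blow it up and divide again.

In all three cases the centres are disjoint unions of projective bundles over $P$. We thus obtain a smooth projective $V\to P$ such that $\bH(V)-\bH(\cA)^G$ is constant. The Chern character of $\bH(\cA)^G$ is the average, over $\gamma\in G$, of the Chern character of the trace of $\gamma$ on $\bH(\cA)$. The term for $\gamma=1$ vanishes by \eqref{GRREq}, because the relative tangent bundle of $\cA$ is pulled back from $P$. For $\gamma\neq1$, the fixed locus consists of $f_\gamma$ sections with conormal bundle $\omega$. The Lefschetz--Riemann--Roch theorem \cite{Do,BFQ} then says that the term is $f_\gamma$ times the quotient of the traces of $\gamma$ on $\sum_a\Lambda^a\omega\,y^a$ and on $\sum_a(-1)^a\Lambda^a\omega$. This is $\tau_\gamma$.
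\end{proof}

\begin{proof}[Proof of Proposition \ref{FamilyProp}]
(1) Take $g=N+1$, in case (a) if $p$ is odd and in case (c) if $p=2$. Then $\ell$ is prime, so $f=f_\gamma$ does not depend on $\gamma$. Put
$$\lambda(t)=\sum_{\zeta^\ell=1,\ \zeta\neq1}\frac{\zeta e^t}{1-\zeta e^t}=1-\ell+\frac1{e^t-1}-\frac{\ell}{e^{\ell t}-1}.$$
At $y=-1$ we have $\rho=1$. By \eqref{TraceEq}, the derivative of $\sum_{\gamma\neq1}\tau_\gamma$ at $y=-1$ is $f\cdot(\lambda(pt)-\lambda(t))$ plus a constant. Therefore
$$H_i'(-1)=\frac f\ell\,(p^i-1)(1-\ell^{i+1})\,\beta_{i+1}\qquad(1\leq i\leq N).$$
This is nonzero for odd $i$.

(2) We use that the derivative of $\rho(\zeta e^t)$ at $t=0$ is $(1+y)\zeta/(1-\zeta)^2$. There are three cases.

\emph{Suppose that $p$ is odd and $y_0\neq1$.} In case (a) with $g=N+1$, formula \eqref{TraceEq} gives
$$H_1(y)=-\frac f8\,(p-1)(1+y)\Bigl(\frac{1-y}2\Bigr)^{g-1}.$$
This does not vanish at $y_0$.

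\emph{Suppose that $p$ is odd and $y_0=1$.} We use case (b) over $\Proj^{N+1}$ with $g=N+2$, and we set $y=1$. For $\gamma=-1$, each of the $2g$ factors in \eqref{TraceDef} has constant term zero, so $\tau_{-1}$ does not contribute to $t^2$. Let $\iota=\sqrt{-1}$, let $\gamma$ be the generator with $\chi(\gamma)=\iota$, and write $\iota^p=\varepsilon\iota$ with $\varepsilon=\pm1$. Since $\rho(v)\rho(-v)=1$, we have
$$\tau_\gamma+\tau_{\gamma^{-1}}=f_\gamma\,(w+w^{-1}),\qquad w=\frac{\rho(\varepsilon\iota e^{pt})}{\rho(\iota e^t)}.$$
The function $\rho(\pm\iota e^t)$ has value $\pm\iota$ and logarithmic derivative $\pm\iota$ at $t=0$. So $w=\varepsilon\exp\bigl((\varepsilon p-1)\iota t+O(t^2)\bigr)$, and
$$H_2(1)=-\frac{\varepsilon f_\gamma}4\,(\varepsilon p-1)^2\neq0.$$

\emph{Suppose that $p=2$.} We use case (c). Let $\zeta$ be a primitive cube root of unity, and put $a=\rho(\zeta)$ and $c=\rho(\zeta^2)$. Formula \eqref{TraceEq} gives
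$$H_1(y)=-\frac{f}{9}\,(1+y)\bigl(a^{g-2}(2a-c)+c^{g-2}(2c-a)\bigr).$$
At $y=y_0$ we have $a\neq c$. Suppose that the last factor vanishes there for both $g=N+1$ and $g=N+2$. Then its two summands vanish separately. If $a=0$, the second summand is $2c^{g-1}\neq0$, and the case $c=0$ is symmetric. If both are nonzero, then $c=2a$ and $a=2c$, which is absurd. So one of the two values of $g$ gives $H_1(y_0)\neq0$.
\end{proof}

\begin{rem}
For $N=1$ and $g=2$, cases (a) and (c) give pencils of K3 surfaces, and both formulas above read $H_1(y)=(p-1)(y^2-1)$. This agrees with the fact that the Hodge bundle of the pencil has degree $p-1$.
\end{rem}

\section{Smooth representatives of cobordism classes}\label{ProofSect}

We keep the assumption that $k$ has characteristic $p>0$. We now prove the converse of Lemma \ref{BasicLem}(3), from which the remaining results of the introduction follow.

\begin{thm}\label{ClassThm}
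Let $X$ be a smooth variety of dimension at most $n$, where $n\geq1$, and let $d\geq64n$. A class in $\Omega^{-d}(X)$ is fibred if and only if it lies in $\bigoplus_iA^i(X)\otimes W_i$.
\end{thm}

We first treat projective spaces, then pass to $X$ by Proposition \ref{TransferProp}, and finally replace linear combinations of families by single families.

\subsection{Projective spaces}

\begin{prop}\label{ProjProp}
Let $1\leq i\leq N$. Every monomial of weight at least $i$ and of degree $\delta\geq4N+12i$ lies in $J_i(N)$.
\end{prop}

\begin{proof}
We use induction on $i$, for all $N$ at once. If the monomial is divisible by some $u_a$, then the claim follows from Lemma \ref{ShiftLem}(2) and the induction hypothesis, or from $J_0(N)=R$ when $i=1$. So we only need to consider monomials in $B$.

\emph{The case $i=1$.} We have
$$\fz\subset J_1(N)\cap B\subset W_1\cap B=b_2\Q[b_1,b_2]\oplus\fz.$$
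Hence $J_1(N)\cap B=b_2\fc\oplus\fz$ for a homogeneous ideal $\fc$ of $\Q[b_1,b_2]$.

Let $V\to\Proj^N$ be smooth and projective of relative dimension $d$. By Lemma \ref{SplitLem}, the coefficient of $t$ in its class is congruent modulo $\fz$ to $b_2\psi$, where $\psi\in\fc$ has degree $d-1$. By Lemma \ref{HodgeLem}(1) and \eqref{ChiEq}, we have $\chi_y(\psi)=12H_1(y)/(1+y)$. Similarly, for a family over $\Proj^{N+1}$, the coefficient of $t^2$ lies in $J_2(N+1)\subset J_1(N)$. It yields an element $\psi\in\fc$ of degree $d$ with $\chi_y(\psi)=12H_2(y)$.

Proposition \ref{FamilyProp} now shows that, for every $y_0\in\C$, there is a homogeneous $\psi\in\fc$ of degree at most $2N+4$ that does not vanish at the point
$$(b_1,b_2)=\Bigl(\frac{1-y_0}2,\frac{(1+y_0)^2}{12}\Bigr).$$
For $y_0=-1$ we use part (1) of that proposition, and otherwise part (2). Up to weighted scaling, these are all the nonzero points of $\C^2$. We can raise the degree of $\psi$ to exactly $2N+4$ without making it vanish at the point. To do so, multiply by a power of $b_1$ if $y_0\neq1$. If $y_0=1$, then $\psi$ has even degree, and we multiply by a power of $b_2$.

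It follows that two general elements of $\fc$ of degree $2N+4$ form a regular sequence. The quotient of $\Q[b_1,b_2]$ by them has Hilbert series
$$\frac{(1-s^{2N+4})^2}{(1-s)(1-s^2)},$$
which is a polynomial of degree $4N+5$. So $b_2\fc$ contains every homogeneous multiple of $b_2$ in $\Q[b_1,b_2]$ of degree at least $4N+8$. This proves the case $i=1$.

\emph{The case $i\geq2$.} Let $\mu\in B$ be a monomial of degree $\delta$ and of weight at least $i$. We proceed in three steps.

\begin{enumerate}
\item Suppose that $\mu=b_m\mu'$, where $2\leq m\leq i+1$ and $\mu'$ has positive weight. If $m\leq i$, put $j=i+1-m$. Then $1\leq j<i$, the weight of $\mu'$ is at least $j$, and $\delta-m\geq4(N+1)+12j$. So $\mu'\in J_j(N+1)$ by induction, and $\mu\in J_i(N)$ by Lemma \ref{ShiftLem}. If $m=i+1$, then $\delta-m\geq4(N+2)+12$, so $\mu'\in J_1(N+2)$. Lemma \ref{ShiftLem} gives $\mu\in J_{i+1}(N+1)\subset J_i(N)$.

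\item Suppose that $\mu$ has a factor $b_m$ with $m\geq i+2$. Then $z_m\in J_i(N)$ by Lemma \ref{ZLem}. Modulo $J_i(N)$ we may therefore replace $b_m$ by a linear combination, possibly zero, of products $b_ab_c$ with $a,c\geq2$ and $a+c=m$. Such a product has weight $m-2\geq i$. Repeating this, we reach monomials of weight at least $i$ in which all indices are at most $i+1$ and at least two indices exceed $1$. These are covered by the first step, so $\mu\in J_i(N)$.

\item The only monomial that remains is $b_1^{\delta-i-1}b_{i+1}$. If $i$ is even, then it lies in $J_i(N)$ by Lemma \ref{ZLem}(1). If $i$ is odd, let $\phi\in J_i(N)\cap B$ be the coefficient of $t^i$ in the class of the family of Proposition \ref{FamilyProp}(1). It lies in $W_i$ and has degree $N+1+i\leq\delta$. By Lemma \ref{HodgeLem}(2), it contains $b_1^Nb_{i+1}$ with a nonzero coefficient. So $b_1^{\delta-N-1-i}\phi\in J_i(N)$ contains $b_1^{\delta-i-1}b_{i+1}$ with a nonzero coefficient. All of its other monomials lie in $J_i(N)$ by the first two steps.\qedhere
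\end{enumerate}
\end{proof}

\subsection{Proofs of the main results}

\begin{lem}\label{SpanLem}
Let $X$ be a smooth variety of dimension at most $n$, and let $0\leq i\leq n$. If $\mu\in R$ is a monomial of weight at least $i$ and of degree $\delta\geq32n$, then $\mu\cdot A^i(X)\subset\cS(X)$.
\end{lem}

\begin{proof}
This is clear for $i=0$, so let $i\geq1$. Put $N=2n-1$ and $K=n-1+i$. Then $K\leq N$ and $4N+12K<32n$. If $\wt\,\mu\geq K$, then $\mu\in J_K(N)$ by Proposition \ref{ProjProp}, and the first inclusion of Proposition \ref{TransferProp} applies.

For smaller weights we fix $\delta$ and use descending induction on the weight. If $\wt\,\mu<K$, then the factors of $\mu$ other than $b_1$ have total degree less than $2K<4n$. So we can write $\mu=b_1^{n-1}\mu'$. The monomial $\mu'$ has weight at least $i$ and degree at least $31n\geq4N+12i$, and hence it lies in $J_i(N)$. The second inclusion of Proposition \ref{TransferProp} gives $\theta_i\mu'\cdot A^i(X)\subset\cS(X)$. But $\theta_i\mu'-\mu$ is a linear combination of monomials of degree $\delta$ and of larger weight, to which the induction hypothesis applies.
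\end{proof}

\begin{proof}[Proof of Theorem \ref{ClassThm}]
The condition is necessary by Lemma \ref{BasicLem}(3). For the converse it suffices to show that $\mu\cdot A^i(X)\subset\cS^\pm(X)$ whenever $0\leq i\leq n$ and $\mu$ is a monomial of weight at least $i$ and of degree $\delta\geq64n$.

Suppose first that $\mu$ is a product of at least two variables. Write $\mu=v\mu'$, where $v=b_1$ if $b_1$ divides $\mu$, and otherwise $v$ is a variable of smallest degree in $\mu$. Then $\deg\mu'\geq32n$. In the first case $\mu'$ has the same weight as $\mu$, and in the second case its weight is at least $16n$. So $\mu'\cdot A^i(X)\subset\cS(X)$ by Lemma \ref{SpanLem}, and $\mu\cdot A^i(X)\subset\cS^\pm(X)$ by Corollary \ref{ZCor}(2).

It remains to treat $\mu=b_\delta$. The element $z_\delta$ is a nonzero multiple of $b_\delta$ plus products of two variables, of weight $\delta-2\geq i$. We may therefore replace $b_\delta$ by $z_\delta$. For $i=0$ we apply Corollary \ref{ZCor}(2). For $i\geq1$ we have $z_\delta\in J^\pm_{n-1+i}(2n-1)$ by Lemma \ref{ZLem}(2), and Proposition \ref{TransferProp} finishes the proof.
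\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Regard the $c_j$ as the elementary symmetric polynomials in $x_1,\dots,x_d$, and the $e_j$ as those in $l_1,\dots,l_r$. Extend $\kappa$ to a linear map on $\Q[c_1,\dots,c_d,l_1,\dots,l_r]$ by averaging over the permutations of the $l_a$. The nonzero coefficients of the monomials of $R$ in the series
$$\prod_{a=1}^dQ(x_a)\cdot\exp\Bigl(\sum_au_al_a\Bigr)$$
form a basis of this polynomial ring. Applying $\kappa$ to the series gives a class $\alpha\in\Omega^{-d}(X)$. Its monomials have at most $d$ factors $b_m$, so it lies in $\bigoplus_iA^i(X)\otimes W_i$.

By Theorem \ref{ClassThm}, we have $M\alpha=[V\to X;L_1,\dots,L_r]$ with $V\to X$ smooth and projective. Comparing coefficients gives the required equalities for $\cE=L_1\oplus\dots\oplus L_r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MorphismCor}]
Take $r=0$. The coefficient of $b_{m_1}\cdots b_{m_s}$ in $[Y\to X]$ is the pushforward of the monomial symmetric function of type $(m_1,\dots,m_s)$, evaluated on $T_f$. The monomial symmetric functions with more than $d$ parts span the ideal $(c_{d+1},c_{d+2},\dots)$. So (1) is a restatement of Theorem \ref{ClassThm}.

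For (2), note that $[\Sigma]^s\in W_s$. Theorem \ref{ClassThm} therefore applies to $[\Sigma]^s[Y\to X]$ as soon as $s\geq n$ and $d+2s\geq64n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{FibringCor}]
Take $r=0$, and let $\delta=\dim Y$. Modulo $W_1$, the class $[X]\in B$ is $b_1^n$ times the Euler number of $X$. A monomial of degree $\delta$ and of weight less than $n$ is divisible by $b_1^n$. By descending induction on the weight, we can therefore write
$$[Y]=\phi\,[X]+\psi,\qquad \phi\in B_{\delta-n},\quad\psi\in W_n\cap B_\delta.$$
Choose $\xi\in A^n(X)$ of degree one. By Theorem \ref{ClassThm}, a positive multiple $M(\phi+\psi\xi)$ is the class of a smooth projective morphism $V\to X$ of relative dimension $\delta-n$. Pushing forward to the point gives $[V]=M(\phi\,[X]+\psi)=M[Y]$.
\end{proof}

\begin{thebibliography}{GMTW}

\bibitem[An]{An} T. Annala, \emph{Chern classes in precobordism theories}, J. Eur. Math. Soc. 25 (2023); arXiv:1911.12493.

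\bibitem[AY]{AY} T. Annala and S. Yokura, \emph{Bivariant algebraic cobordism with bundles}, arXiv:1911.12484.

\bibitem[BH]{BH} T. Bachmann and M. J. Hopkins, \emph{Motivic Eilenberg--Mac Lane spaces at the characteristic}, arXiv:2611.02320.

\bibitem[BFQ]{BFQ} P. Baum, W. Fulton and G. Quart, \emph{Lefschetz--Riemann--Roch for singular varieties}, Acta Math. 143 (1979).

\bibitem[BSY]{BSY} J.-P. Brasselet, J. Sch\"urmann and S. Yokura, \emph{Hirzebruch classes and motivic Chern classes for singular spaces}, J. Topol. Anal. 2 (2010).

\bibitem[Bu]{Bu} J. Buchanan, \emph{Algebraic cobordism and the Lazard ring}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[CD]{CD} X. Chen and H. Ding, \emph{Comparison of Lazard ring and diagonal of algebraic cobordism}, arXiv:2612.15456.

\bibitem[CHS]{CHS} S. S. Chern, F. Hirzebruch and J.-P. Serre, \emph{On the index of a fibered manifold}, Proc. Amer. Math. Soc. 8 (1957).

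\bibitem[CF]{CF} P. E. Conner and E. E. Floyd, \emph{Fibring within a cobordism class}, Michigan Math. J. 12 (1965).

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[Do]{Do} P. Donovan, \emph{The Lefschetz--Riemann--Roch formula}, Bull. Soc. Math. France 97 (1969).

\bibitem[Eb]{Eb} J. Ebert, \emph{Algebraic independence of generalized MMM-classes}, Algebr. Geom. Topol. 11 (2011).

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GMTW]{GMTW} S. Galatius, I. Madsen, U. Tillmann and M. Weiss, \emph{The homotopy type of the cobordism category}, Acta Math. 202 (2009).

\bibitem[Gr]{Gr} M. Gros, \emph{Classes de Chern et classes de cycles en cohomologie de Hodge--Witt logarithmique}, M\'em. Soc. Math. France 21 (1985).

\bibitem[Hu]{Hu} C. Huang, \emph{Smoothing low-dimensional cycles in algebraic cobordism}, arXiv:2605.04347.

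\bibitem[KV]{KV} J. Koll\'ar and C. Voisin, \emph{Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension}, Ann. of Math. 200 (2024).

\bibitem[Ko]{Ko} D. Kotschick, \emph{Topologically invariant Chern numbers of projective varieties}, Adv. Math. 229 (2012).

\bibitem[LeeP]{LeeP} Y.-P. Lee and R. Pandharipande, \emph{Algebraic cobordism of bundles on varieties}, J. Eur. Math. Soc. 14 (2012).

\bibitem[LM]{LM} M. Levine and F. Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem[MB]{MB} L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\Proj^1$}, Ast\'erisque 86 (1981).

\bibitem[NS\O]{NSO} N. Naumann, M. Spitzweck and P. A. {\O}stv{\ae}r, \emph{Motivic Landweber exactness}, Doc. Math. 14 (2009).

\bibitem[Sch]{Sch} S. Schr\"oer, \emph{Some Calabi--Yau threefolds with obstructed deformations over the Witt vectors}, Compos. Math. 140 (2004).

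\bibitem[Sz]{Sz} L. Szpiro, \emph{Propri\'et\'es num\'eriques du faisceau dualisant relatif}, Ast\'erisque 86 (1981).

\bibitem[To]{To} B. Totaro, \emph{Chern numbers for singular varieties and elliptic homology}, Ann. of Math. 151 (2000).

\bibitem[Yo]{Yo} S. Yokura, \emph{Oriented bivariant theories, I}, Internat. J. Math. 20 (2009).

\end{thebibliography}

\end{document}
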